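\documentclass{amsart}
\usepackage{amssymb,enumerate,a4wide}

\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Ntrl}{\mathbb{N}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The remainder in Weyl's law for almost every density on a Carnot manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
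\maketitle

\begin{abstract}
Let $P\geq 0$ be a Rockland differential operator of order $m$ on a compact Carnot manifold of dimension $n\geq 4$, depth $r$ and homogeneous dimension $Q$. The number of eigenvalues of $Pu=\lambda_j^m\rho u$ with $\lambda_j\leq\lambda$ is asymptotic to a multiple of $\lambda^Q$. We prove that for almost every smooth positive function $\rho$ the remainder is $O(\lambda^{Q-\kappa+\eps})$, where $\kappa=\min\{1,\frac{n+1}{2r}\}$. When $n\geq 2r-1$ this is H\"ormander's exponent. For sub-Laplacians the result applies to almost every metric in each conformal class, and $\kappa>\frac12$ whatever the step. The proof uses no wave parametrix. It combines approximate homogeneity with respect to an Euler vector field with the Bourgain--Demeter--Guth decoupling theorem, applied in the space of functions $\rho$.
\end{abstract}

\section{Introduction}
The subject of this paper is the error term in Weyl's law on a compact Carnot manifold $(M,H)$. Write $n$ for the dimension, $r$ for the depth and $Q$ for the homogeneous dimension. Let $P\geq0$ be a Rockland differential operator of order $m$, for instance a sub-Laplacian. Given a smooth function $\rho>0$, let $N(\lambda;\rho)$ be the number of eigenvalues $\lambda_j\in[0,\lambda]$ of the problem
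\[
    Pu=\lambda_j^m\rho u.
\]
It is known that $N(\lambda;\rho)\sim \Wc(\rho)\lambda^Q$. For scalar elliptic operators, H\"ormander \cite{Hormander} proved that the error is $O(\lambda^{Q-1})$. We show (Theorem \ref{main}) that if $n\geq\max\{4,2r-1\}$, then
\[
    N(\lambda;\rho)=\Wc(\rho)\lambda^Q+O(\lambda^{Q-1+\eps})
\]
for almost every $\rho$ and every $\eps>0$. We assume nothing about the osculating groups, which may vary from point to point, and nothing about closed or abnormal geodesics. For $4\leq n<2r-1$ we obtain a weaker estimate. These results give explicit exponents in McDonald's conjectured refinement of Connes' trace theorem \cite[Conjecture 1]{McDonald}, for the operators $(1+\rho^{-1}P)^{-Q/m}$.

H\"ormander's proof rests on a parametrix for the wave group over a fixed interval of time, and no such parametrix is known on a general Carnot manifold. We use two substitutes. The first is the approximate homogeneity on which the calculus of van Erp and Yuncken \cite{vEY} is built. It determines the spectral density up to a relative resolution of about $\lambda^{-1/r}$. The second is averaging over $\rho$, which takes us from there to a relative resolution of about $\lambda^{-1}$.

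A commutative model shows how the averaging works. Suppose that each point $x\in[0,1]^n$ carried a counting function of its own, evaluated at $\lambda^m\rho(x)$. The part of the total count oscillating with frequency $\mu$ would be a superposition of integrals
\[
    F(\rho)=\int_{[0,1]^n}a(x)e^{i\mu\rho(x)}\,dx,
\]
where all that we know about $a$ is a bound. For one particular $\rho$ there need be no cancellation. But if $\rho(x)=\rho_0(x)+s\cdot x$, then Plancherel's theorem shows that $F$ has norm $O(\mu^{-n/2})$ in $L_2(ds)$. To deal with all $\lambda$ at once we need higher moments of $F$. When $\rho$ ranges over polynomials, these are integrals of Vinogradov type.

The model is not literally correct, since $P$ does not commute with $\rho$. However, one feature of it survives. Regard the contribution of a small cube as a function of $\rho$. By the Trotter product formula, its Fourier transform lives on the cone over the convex hull of the functionals $\rho\mapsto\rho(x)$, where $x$ is near the cube. On polynomials in one variable, these convex hulls lie in the boxes adapted to the moment curve. The decoupling theorem of Bourgain, Demeter and Guth \cite{BDG} therefore gives square root cancellation between different cubes. The contribution of a single cube is controlled by the same estimate at lower frequencies, and the proof closes by induction on scales.

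\section{Background material}
\subsection{Carnot manifolds and Rockland operators}
Throughout, $M$ is a compact manifold without boundary, of dimension $n$, with a fixed smooth positive density $dx$. A Carnot structure of depth $r$ is a chain of sub-bundles $0=H^0\subseteq H^1\subseteq\cdots\subseteq H^r=TM$ such that the bracket of a section of $H^j$ with a section of $H^k$ is a section of $H^{j+k}$. Its homogeneous dimension is $Q=\sum_k k\,\mathrm{rank}(H^k/H^{k-1})$.

Fix finitely many vector fields $X_j\in C^\infty(M,H^{d_j})$, $1\leq d_j\leq r$, such that those with $d_j\leq k$ span $H^k$ at every point. For a word $\alpha=(j_1,\ldots,j_l)$ put $X^\alpha=X_{j_1}\cdots X_{j_l}$ and $[\alpha]=d_{j_1}+\cdots+d_{j_l}$. A differential operator has order at most $m$ if it is a finite sum $\sum_{[\alpha]\leq m}b_\alpha X^\alpha$ with smooth coefficients. It is \emph{Rockland} if its principal symbol at each point is injective on the smooth vectors of every nontrivial irreducible unitary representation of the osculating group. From now on $P$ is a formally self-adjoint, non-negative, scalar Rockland operator of order $m\geq1$.

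\subsection{Weyl's law and the trace theorem}
We use the following results of Dave and Haller \cite[Lemma 1, Theorems 1 and 2, Corollary 3]{DH}. The operator $P$ is essentially self-adjoint with compact resolvent, and $(1+P)^{z}$ belongs to the van Erp--Yuncken class $\Psi^{mz}_H(M)$. Operators of order zero are bounded on $L_2$ \cite[Proposition 3.9]{DH2}, so
\begin{equation}\label{maximal}
    \|X^\alpha u\|_{L_2}\leq C_\alpha\|(1+P)^{[\alpha]/m}u\|_{L_2}.
\end{equation}
The heat kernel satisfies
\begin{equation}\label{heat}
    e^{-tP}(x,x)\leq C(1+t^{-Q/m}),\quad t>0.
\end{equation}
Let $C^\infty_+(M)$ be the set of strictly positive smooth functions. For $\rho\in C^\infty_+(M)$, the operator $\rho^{-1}P$ is Rockland and non-negative on $L_2(M,\rho\,dx)$, and
\begin{equation}\label{weyl}
    \lim_{\lambda\to\infty}\lambda^{-Q}N(\lambda;\rho)=\Wc(\rho):=\int_M\rho^{Q/m}\,d\omega.
\end{equation}
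Here $\omega$ is the leading heat coefficient of $P$ divided by $\Gamma(1+Q/m)$. The factor $\rho^{Q/m}$ appears because this coefficient is computed from the heat kernel of the principal symbol.

Let $\lambda(j,T)$ denote the eigenvalues of a compact operator $T$ in order of non-increasing modulus. McDonald \cite[Theorem 2.3]{McDonald} proved Connes' trace theorem for Carnot manifolds in the form
\begin{equation}\label{ctt}
    \sum_{j=0}^{J}\lambda(j,T)=\frac{\Res(T)}{Q}\log J+O(1),\quad T\in\Psi^{-Q}_H(M),
\end{equation}
where $\Res$ is the noncommutative residue. He conjectured for self-adjoint $T$ that $\lambda(j,T)=Q^{-1}\Res(T)j^{-1}+O(j^{-1-\delta})$ with some $\delta>0$. He quotes $\delta=1/\dim M$ for the trivial filtration, and the analogue of this exponent is $1/Q$.

\subsection{The remainder estimate for Carnot manifolds}
We understand ``almost every" in the sense of prevalence \cite{HSY}. A Borel subset of $C^\infty(M,\Rl)$ is \emph{shy} if some compactly supported probability measure gives measure zero to all of its translates. Shy sets have empty interior, and a countable union of shy sets is shy. A property holds for almost every $\rho\in C^\infty_+(M)$ if it holds outside a shy set. Put
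\[
    \kappa:=\min\Big\{1,\frac{n+1}{2r}\Big\}.
\]

\begin{theorem}\label{main}
Let $(M,H)$ be a compact Carnot manifold of dimension $n\geq4$, and let $P\geq0$ be a Rockland differential operator. For almost every $\rho\in C^\infty_+(M)$ we have
\begin{equation}\label{main_estimate}
    N(\lambda;\rho)=\Wc(\rho)\lambda^Q+O(\lambda^{Q-\kappa+\eps})\quad\text{for every }\eps>0.
\end{equation}
\end{theorem}

We deduce this from a statement about finite dimensional families. Embed $M$ in a Euclidean space, and let $V_D$ be the space of restrictions to $M$ of real polynomials of degree at most $D$.

\begin{theorem}\label{quantitative}
Let $n\geq4$, $D\geq1$ and $\kappa_D=\min\{\kappa,\frac{D+1}{D+2}\}$. Let $V\supseteq V_D$ be a finite dimensional subspace of $C^\infty(M,\Rl)$, with Lebesgue measure $d\rho$, and let $K$ be a compact subset of $V_+:=V\cap C^\infty_+(M)$. For every $\eps>0$ there is $C$ such that
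\[
    \Big(\int_K\,\sup_{\Lambda\leq\lambda\leq2\Lambda}\big|N(\lambda;\rho)-\Wc(\rho)\lambda^Q\big|^2\,d\rho\Big)^{1/2}\leq C\Lambda^{Q-\kappa_D+\eps},\quad\Lambda\geq1.
\]
\end{theorem}

In terms of the trace theorem, the result reads as follows.

\begin{corollary}\label{trace_corollary}
Let $n\geq4$. For almost every $\rho$, the operator $T=(1+\rho^{-1}P)^{-Q/m}\in\Psi^{-Q}_H(M)$ satisfies
\[
    \lambda(j,T)=\frac{\Res(T)}{Q}j^{-1}+O(j^{-1-\delta})\quad\text{for every }\delta<\kappa/Q.
\]
In particular, every $\delta<1/Q$ is allowed when $n\geq2r-1$.
\end{corollary}

For sub-Laplacians, changing $\rho$ amounts to a conformal change of metric.

\begin{corollary}\label{sr_corollary}
Let $(M,H^1,g)$ be a compact equiregular sub-Riemannian manifold of dimension $n\geq4$ and step $r$. For almost every $\rho$ the following holds. For every smooth positive volume form, the counting function of the square root of the sub-Laplacian of the metric $\rho g$ satisfies \eqref{main_estimate}. We always have $\kappa>\frac12$. We have $\kappa=1$ in step two, in step three with $n\geq5$, and in general when $n\geq2r-1$.
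\end{corollary}

Step three includes the $(2,3,5)$ distributions. All four statements are proved in Section \ref{final_section}.

\subsection{Relation to earlier work and open problems}
The leading term in Weyl's law for equiregular sub-Laplacians is due to M\'etivier \cite{Metivier}. Complete heat expansions were obtained in \cite{CHT}, and in \cite{DH} for Rockland operators. The recent papers \cite{LMSZ,Ponge} also concern leading terms. Finer information is available in special geometries. Examples are Strichartz's estimate on Heisenberg nilmanifolds \cite{Strichartz}, the wave trace formula on contact three-manifolds \cite{CdV}, and Savale's remainder $O(\lambda^{Q-1})$ on quasi-contact four-manifolds \cite{Savale}. We know of no earlier result giving H\"ormander's exponent for typical operators on Carnot manifolds of the present generality.

Weyl remainders for typical Riemannian metrics have been studied by averaging over flat tori \cite{PT}, and by Canzani and Galkowski \cite{CG}, who gain a power of a logarithm by controlling the geodesic flow. Those papers improve on H\"ormander's bound, whereas our problem is to reach it.

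Several ideas below come from elsewhere. Section \ref{euler_section} is a commutator argument with the generator of dilations, in the tradition of Mourre \cite{Mourre}. Averaging over a potential to control the density of states goes back to Wegner \cite{Wegner}. Lemma \ref{support} is a version of the support theorem for the Weyl functional calculus \cite{Anderson}. The passage from a curve to a cone in Appendix \ref{appendix} is the iteration of Pramanik and Seeger \cite{PS}, as used in \cite{BD}.

Our results leave three questions open. We do not know whether $\kappa$ can be replaced by $1$ when $n<2r-1$; the loss occurs only in Step 1 of Proposition \ref{induction}. We do not know whether $\eps$ can be removed. Finally, we do not treat arbitrary self-adjoint $T\in\Psi^{-Q}_H(M)$.

\section{Preliminaries on semiclassical estimates}
Let $0<h\leq1$, and put
\[
    A=A_\rho:=h^mP-\rho,\qquad G(z):=(A-z)^{-1}.
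\]
Let $\theta$ be the indicator function of $(-\infty,0]$. By the min-max principle,
\begin{equation}\label{birman_schwinger}
    N(h^{-1};\rho)=\Tr\,\theta(A_\rho).
\end{equation}
Unless we say otherwise, estimates are uniform in $h$, for $\rho$ in a compact subset of $C^\infty_+(M)$, and for $z$ in a bounded set. We write $O(h^\infty)$ for a quantity which is $O(h^N)$ for all $N$.

\subsection{Sobolev spaces}
Let $\Hc^s$ be the Hilbert space with norm $\|u\|_s=\|(1+h^mP)^su\|_{L_2}$. Call an operator \emph{admissible of order $l$ and size $S$} if it is a sum $\sum_{[\alpha]\leq l}b_\alpha h^{[\alpha]}X^\alpha$ with $|X^\beta b_\alpha|\leq C_\beta Sh^{-[\beta]}$ for all $\beta$. Products and adjoints of admissible operators are admissible. Let $\nu_x$ be the measure on $\Rl$ defined by $\nu_x(f)=f(A)(x,x)$.

\begin{lemma}\label{sobolev}
Let $s\in\Rl$, and let $N>Q$ be an integer.
\begin{enumerate}[{\rm (i)}]
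\item An admissible operator of order $l$ and size $S$ maps $\Hc^{s+l/m}$ to $\Hc^s$ with norm $O(S)$.
\item $G(z)$ maps $\Hc^s$ to $\Hc^{s+1}$ with norm $O(|\Im z|^{-1})$. For $s=0$ this holds whenever $\rho$ is real, bounded and measurable.
\item We have $\|\delta_x\|_{-N}^2\lesssim h^{-Q}$ and $\int(1+E^2)^{-N}d\nu_x(E)\lesssim h^{-Q}$, uniformly in $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B$ be as in (i) and $s\in\Ntrl$. Then $(1+h^mP)^sB$ is admissible of order $sm+l$, and the bound follows from \eqref{maximal}. Duality and interpolation give all real $s$.

If $u=G(z)v$, then $(1+h^mP)u=v+(1+\rho+z)u$, so $\|u\|_{s+1}\lesssim\|v\|_s+\|u\|_s$. Starting from $\|u\|_0\leq|\Im z|^{-1}\|v\|_0$, induction gives (ii) for $s\in\Ntrl$. Duality and interpolation again give the rest.

Finally, $\|\delta_x\|^2_{-N}=\Gamma(2N)^{-1}\int_0^\infty t^{2N-1}e^{-t}e^{-th^mP}(x,x)\,dt\lesssim h^{-Q}$ by \eqref{heat}. The integral in (iii) equals $\|G(i)^N\delta_x\|_0^2$.
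\end{proof}

\subsection{Functional calculus}
Let $\mu\geq1$. We say that $f$ has \emph{scale} $\mu$ if it is supported in a fixed bounded interval and $|f^{(k)}|\leq C_k\mu^k$ for all $k$. For any given $N$, such a function has an extension $\tilde f$ supported in $|\Im z|\leq\mu^{-1}$ with $|\bar\partial\tilde f|\lesssim\mu(\mu|\Im z|)^N$. The Helffer--Sj\"ostrand formula \cite[Chapter 8]{DS} and a direct integration give
\begin{equation}\label{HS}
    f(A)=\frac1\pi\int\bar\partial\tilde f(z)\,G(z)\,d^2z,\qquad\int|\bar\partial\tilde f(z)|\,|\Im z|^{-a}\,d^2z\lesssim\mu^a,\quad0\leq a\leq N.
\end{equation}

We normalise the Fourier transform by $g(E)=\frac1{2\pi}\int\hat g(t)e^{itE}dt$. The \emph{spectrum} of a function is the support of its Fourier transform. Let $\Gc$ be the space of Schwartz functions on $\Rl$ with spectrum in $\{\frac12\leq|t|\leq2\}$. Our estimates are always uniform for $g$ in bounded subsets of the Schwartz space.

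The next lemma says that the potential only matters within distance about $h\mu$. Distances refer to a fixed Riemannian metric.

\begin{lemma}\label{locality}
Let $\eps>0$, $\mu\geq h^{-\eps}$ and $h^{1-\eps}\mu\leq\delta\leq1$. Let $U,U'$ be real measurable functions, bounded by a fixed constant, which agree on the $\delta$-neighbourhood of a Borel set $q$. For every Schwartz function $g$,
\[
    \Tr\big(\one_q\,g(\mu(h^mP-U))\big)=\Tr\big(\one_q\,g(\mu(h^mP-U'))\big)+O(h^\infty).
\]
\end{lemma}
\begin{proof}
By min-max and \eqref{weyl}, both operators have $O(h^{-Q}(1+E)^{Q/m})$ eigenvalues below $E\geq0$. So at a cost of $O(h^\infty)$ we may replace $g(\mu\,\cdot)$ by its product $f$ with a fixed cut-off equal to $1$ near zero. The resulting operators have rank $O(h^{-Q})$, so it suffices to estimate an operator norm.

Let $G,G'$ be the two resolvents, so that $G-G'=G'(U-U')G$. Choose cut-offs $\chi_1,\ldots,\chi_N$ supported in the $\delta$-neighbourhood of $q$, with $|X^\beta\chi_k|\lesssim\delta^{-[\beta]}$, such that $\chi_1=1$ on $q$ and $\chi_{k+1}=1$ near the support of $\chi_k$. Then
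\[
    (U-U')G\one_q=(-1)^N(U-U')G[h^mP,\chi_N]G\cdots[h^mP,\chi_1]G\one_q.
\]
Each commutator is admissible of order $m-1$ and size $h/\delta$. By Lemma \ref{sobolev} and \eqref{HS}, the norm of $(f(h^mP-U)-f(h^mP-U'))\one_q$ is $O(\mu^2(h\mu/\delta)^N)$ for every $N$.
\end{proof}

Let $V$ be a finite dimensional subspace of $C^\infty(M,\Rl)$. For $x\in M$, let $\ev_x\in V^*$ be evaluation at $x$.

\begin{lemma}\label{support}
Let $\pi:M\to M$ be a Borel map, $q$ a Borel set and $\mu\geq1$. Let $g$ be a Schwartz function with spectrum in a compact set $J$. The function
\[
    F(\rho)=\Tr\big(\one_q\,g(\mu(h^mP-\rho\circ\pi))\big),\quad\rho\in V,
\]
satisfies $|F(\rho)|\lesssim h^{-Q}(1+|\rho|)^Q$ on all of $V$. Its spectrum is contained in $\{-\mu t\xi:t\in J,\ \xi\in\mathcal C\}$, where $\mathcal C$ is the closed convex hull of $\{\ev_{\pi(x)}:x\in M\}$.
\end{lemma}
\begin{proof}
Min-max and \eqref{weyl} give the stated bound for the trace norm of $g(\mu(h^mP-\rho\circ\pi))$. For $u,v\in L_2(M)$, the Trotter product formula gives
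\[
    \langle e^{it\mu(h^mP-\rho\circ\pi)}u,v\rangle=\lim_{k\to\infty}\langle(e^{it\mu h^mP/k}e^{-it\mu\rho\circ\pi/k})^ku,v\rangle.
\]
If $\pi$ takes finitely many values, the $k$th term on the right is a finite linear combination of functions $e^{-it\mu\langle\xi,\rho\rangle}$, where each $\xi$ is an average of $k$ of the points $\ev_{\pi(x)}$. A general $\pi$ is a uniform limit of such maps with values in $\pi(M)$. Pointwise limits dominated by a polynomial are limits of tempered distributions, so the left side has spectrum in $-\mu t\,\mathcal C$. Now integrate against $\hat g(t)$ and sum over an orthonormal basis. The partial sums are dominated by the trace norm.
\end{proof}

\section{The Euler vector field and the spectral density}\label{euler_section}
In this section $\rho$ is fixed. Choose an even real Schwartz function $\varphi$ with $\hat\varphi=1$ on $[-1,1]$ and spectrum in $[-2,2]$, and put $\theta_\mu(E)=(\theta*\varphi)(\mu E)$. We will prove the following.

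\begin{proposition}\label{short_time}
\begin{enumerate}[{\rm (i)}]
\item Let $\eps>0$, $g\in\Gc$ and $h^{-\eps}\leq\mu\leq h^{-1/r+\eps}$. Then $g(\mu A)(x,x)=O(h^\infty)$, uniformly in $x$.
\item For $\mu\geq1$ and every $N$, we have $h^Q\Tr\,\theta_\mu(A)=\Wc(\rho)+O(h\mu^{r+2}+\mu^{-N})$.
\end{enumerate}
\end{proposition}

\subsection{Commutators with the Euler vector field}
Fix $x_0\in M$. Choose $n$ of the $X_j$ which form a frame adapted to the filtration near $x_0$, and denote their weights by $e_1,\ldots,e_n$. Let $y_1,\ldots,y_n$ be the corresponding canonical coordinates of the first kind centred at $x_0$, and give $y_i$ weight $e_i$. Let $I^k$ be the ideal of smooth functions whose Taylor series at $x_0$ contains only monomials of weight at least $k$. Thus $I^k=C^\infty(M)$ for $k\leq0$. The coordinates are privileged \cite[Section 7]{CP}, so that $X_jI^k\subseteq I^{k-d_j}$.

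Let $Y$ be a vector field on $M$ equal to $\sum_ie_iy_i\partial_{y_i}$ near $x_0$. Then $YI^k\subseteq I^k$ and $YC^\infty(M)\subseteq I^1$. Moreover,
\begin{equation}\label{bracket}
    [Y,X_j]+d_jX_j\in\sum_lI^{d_l-d_j+1}X_l.
\end{equation}
Indeed, the coefficient of $\partial_{y_i}$ in $X_j$ lies in $I^{e_i-d_j}$, and $Y-k$ maps $I^k$ into $I^{k+1}$. So the coefficient of $\partial_{y_i}$ on the left lies in $I^{e_i-d_j+1}$. Inverting the matrix of the frame by Cramer's rule gives $\partial_{y_i}\in\sum_lI^{d_l-e_i}X_l$, and \eqref{bracket} follows.

Write $\ad_YB=[Y,B]$. Since $Y$ vanishes at $x_0$ and has divergence $Q$ there, every smoothing operator $B$ satisfies
\begin{equation}\label{diagonal}
    (\ad_YB)(x_0,x_0)=Q\,B(x_0,x_0).
\end{equation}
All of these choices can be made to depend smoothly on $x_0$ on each set of a finite cover. The estimates below are therefore uniform in $x_0$.

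Define
\[
    \Ac^{l,a}=\sum_{[\alpha]\leq l}I^{[\alpha]+a}X^\alpha,\qquad\Kc^j=\Ac^{m+j(r-1),\,j-m}.
\]
An \emph{error of type $j\geq1$} is an element of $h^m\Kc^j$. Multiplication by a function in $I^1$ also counts as an error of type $1$. Apart from the factor $h^m$, the coefficients are independent of $h$.

\begin{lemma}\label{types}
The operator $P_1:=\ad_YP+mP$ lies in $\Kc^1$. If $R$ is an error of type $j$, then $\ad_YR$ is a sum of errors of types $j$ and $j+1$.
\end{lemma}
\begin{proof}
The Leibniz rule gives $\Ac^{l,a}\Ac^{l',a'}\subseteq\Ac^{l+l',a+a'}$. Together with \eqref{bracket}, this yields
\[
    \ad_Y(bX^\alpha)\in(Yb-[\alpha]b)X^\alpha+b\,\Ac^{[\alpha]+r-1,\,1-[\alpha]}.
\]
Hence $\ad_Y\Ac^{l,a}\subseteq\Ac^{l,a}+\Ac^{l+r-1,a+1}$, which proves the second assertion. For the first, let $[\alpha]\leq m$. The second term above lies in $\Kc^1$. Also $Yb+(m-[\alpha])b\in I^{[\alpha]+1-m}$: this is vacuous if $[\alpha]<m$, and says that $Yb\in I^1$ if $[\alpha]=m$.
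\end{proof}

\begin{lemma}\label{words}
Let $R_1,\ldots,R_l$ be errors whose types add up to $J$, and let $B(z)=G(z)R_1G(z)\cdots R_lG(z)$. If $f$ has scale $\mu$, then $\int\bar\partial\tilde f(z)B(z)\,d^2z$ has a continuous kernel, and its value at $(x_0,x_0)$ is $O(h^{-Q}\mu(h\mu^{r+1})^J)$.
\end{lemma}
\begin{proof}
Let $\eta=|\Im z|\leq1$ and $\ell=C_0h/\eta$, where $C_0\geq1$ is a large constant. Put $L=2\cdot r!$. Choose a function $|x|$, positive away from $x_0$, such that $|x|^L$ is smooth and equals $\sum_iy_i^{L/e_i}$ near $x_0$. Then $|b|\lesssim|x|^k$ for $b\in I^k$ and $k\geq0$. Define
\[
    w=(1+|x|^L/\ell^L)^{1/L}\ \text{ if }\ell<1,\qquad w=1\ \text{ if }\ell\geq1.
\]
Since $|x|^L\in I^L$, we have $|X^\beta w^k|\lesssim\ell^{-[\beta]}w^k$ for every integer $k$. We use the norms $\|u\|_{s,k}=\|w^ku\|_s$, for finitely many pairs $(s,k)$.

The operator $w^kAw^{-k}-A$ is admissible of order $m-1$ and size $h/\ell=\eta/C_0$. If $C_0$ is large, Lemma \ref{sobolev} and a Neumann series give
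\begin{equation}\label{weighted_G}
    \|G(z)u\|_{s+1,k}\lesssim\eta^{-1}\|u\|_{s,k},\qquad\|G(i)u\|_{s+1,k}\lesssim\|u\|_{s,k}.
\end{equation}

Next, let $R=h^mbX^\alpha$ be an error of type $j$. Then $b\in I^e$, where $e=\max\{0,[\alpha]+j-m\}\leq jr$. Hence $|X^\beta b|\lesssim\ell^ew^eh^{-[\beta]}$ for all $\beta$. It follows that $w^kRw^{-k-jr}$ is admissible of size
\[
    h^{m-[\alpha]}\ell^e\lesssim h^j\eta^{-e}\leq(h\eta^{-r})^j.
\]
A function in $I^1$ likewise gives size $\ell\lesssim h\eta^{-r}$. So, for some $s_0$ depending only on $j$,
\begin{equation}\label{weighted_R}
    \|Ru\|_{s,k}\lesssim(h\eta^{-r})^j\|u\|_{s+s_0,k+jr}.
\end{equation}

In each factor of $B(z)$, substitute
\[
    G(z)=\sum_{k<N}(z-i)^kG(i)^{k+1}+(z-i)^NG(i)^NG(z).
\]
The terms which never use the last summand are polynomials in $z$, and integrate to zero against $\bar\partial\tilde f$. Every other term gains $N$ in the Sobolev scale. If $N$ is large, \eqref{weighted_G} and \eqref{weighted_R} show that such a term $B'(z)$ satisfies
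\[
    \|B'(z)u\|_{Q+1,0}\lesssim\eta^{-l-1}(h\eta^{-r})^J\|u\|_{-Q-1,Jr}.
\]
Since $w(x_0)=1$, we have $w^k\delta_{x_0}=\delta_{x_0}$. As $l\leq J$, Lemma \ref{sobolev}(iii) gives $|B'(z)(x_0,x_0)|\lesssim h^{-Q}\eta^{-1}(h\eta^{-r-1})^J$. Now apply \eqref{HS}.
\end{proof}

\subsection{Proof of Proposition \ref{short_time}}
Choose $a\in C^\infty_c(\Rl)$ equal to $1$ near zero and supported in $|E|\leq\frac12\min\rho$.

\begin{proof}[Proof of {\rm (i)}]
Put $\rho_0=\rho(x_0)$ and $\Theta=m(E+\rho_0)\partial_E$. We have
\[
    \ad_YA=-m(A+\rho_0)+R,\qquad R=h^mP_1-Y\rho-m(\rho-\rho_0),
\]
and $R$ is a sum of errors of type $1$. On $z$-dependent operators, define $\Ec B=\ad_YB-m\partial_z((z+\rho_0)B)$. From $\ad_YG=-G(\ad_YA)G$ and $\partial_zG=G^2$ we obtain
\[
    \Ec G=-GRG.
\]
The map $\Ec+m$ is a derivation, and acts as $\ad_Y$ on operators independent of $z$. By Lemma \ref{types} and induction, $\Ec^kG$ is a linear combination of words as in Lemma \ref{words}, with $1\leq J\leq k$.

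Observe that $\Theta(E-z)^{-1}=-m\partial_z((z+\rho_0)(E-z)^{-1})$. So for $f$ of scale $\mu$,
\[
    \sum_{l=0}^k\binom kl\ad_Y^{k-l}\big((\Theta^lf)(A)\big)=\frac1\pi\int\bar\partial\tilde f\;\Ec^kG\,d^2z.
\]
Evaluate the kernels at $(x_0,x_0)$. By \eqref{diagonal} and Lemma \ref{words},
\begin{equation}\label{euler_estimate}
    |\nu_{x_0}((\Theta+Q)^kf)|\lesssim h^{-Q}\mu(1+h\mu^{r+1})^k.
\end{equation}
For $k=0$ this holds by Lemma \ref{sobolev}(iii).

The coefficient of $\Theta$ does not vanish on the support of $a$. We can therefore write $a\,\partial_E^k=\sum_{l\leq k}(\Theta+Q)^l\circ a_l$, with $a_l$ smooth and supported in the support of $a$. Since $\hat g$ vanishes near zero, $g=g_k^{(k)}$ for some $g_k\in\Gc$. Thus
\[
    a(E)g(\mu E)=\mu^{-k}\sum_{l\leq k}(\Theta+Q)^l\big(a_l(E)g_k(\mu E)\big).
\]
By \eqref{euler_estimate},
\[
    |\nu_{x_0}(a\,g(\mu\,\cdot))|\lesssim h^{-Q}\mu(\mu^{-1}+h\mu^r)^k.
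\]
This is $O(h^\infty)$, because $\mu^{-1}+h\mu^r\leq2h^\eps$ and $k$ is arbitrary. The function $(1-a)g(\mu\,\cdot)$ contributes $O(h^\infty)$ by Lemma \ref{sobolev}(iii).
\end{proof}

\begin{proof}[Proof of {\rm (ii)}]
Let $f$ be the function $a\theta_\mu+(1-a)\theta$, cut off smoothly to the left of $-\max\rho-1$. Then $f$ has scale $\mu$, and $h^Q\Tr(f-\theta_\mu)(A)=O(\mu^{-N})$.

Keep $f$ fixed and let $h$ vary. The operator $R'=(\ad_Y+h\partial_h)A=h^mP_1-Y\rho$ is a sum of errors of type $1$, and $(\ad_Y+h\partial_h)G=-GR'G$. By \eqref{diagonal} and Lemma \ref{words},
\[
    h\partial_h\big(h^Qf(A)(x_0,x_0)\big)=O(h\mu^{r+2}).
\]
Integrating in $x_0$ and $h$, we find that $h^Q\Tr f(A)$ differs from its limit as $h\to0$ by $O(h\mu^{r+2})$. By \eqref{weyl}, \eqref{birman_schwinger} and dominated convergence, the limit is
\[
    -\int_{\mathrm{supp}\,a}f'(E)\Wc(\rho+E)\,dE=\int a(E)\,\mu\varphi(\mu E)\,\Wc(\rho+E)\,dE+O(\mu^{-N}).
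\]
The function $a(E)\Wc(\rho+E)$ is smooth, $\int\varphi=1$, and all higher moments of $\varphi$ vanish. So the limit is $\Wc(\rho)+O(\mu^{-N})$.
\end{proof}

\section{Decoupling in the space of densities}
From now on, $V\supseteq V_D$ is as in Theorem \ref{quantitative}, and $h$ is a small power of $2$. Frequencies $\mu$ are powers of $2$ lying between a fixed positive power of $h^{-1}$ and $h^{-1}$. All other scales are rounded to powers of $2$, which affects only constants.

\subsection{Cells and local traces}
Near each point of $M$, some $n$ of the ambient Euclidean coordinates form a chart. Partition $M$ into finitely many Borel sets, each with compact closure in such a chart. A \emph{cell of side $\delta\leq1$} is the intersection of one of these sets with a dyadic cube of side $\delta$ in its chart. It has volume $O(\delta^n)$, and is the disjoint union of at most $(\delta/\delta')^n$ cells of side $\delta'\leq\delta$. The manifold is a disjoint union of finitely many cells of side $1$.

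For a Borel set $q$, define functions of $\rho\in V_+$ by
\[
    \tau_q[f](\rho)=h^Q\Tr(\one_qf(A_\rho))=h^Q\int_q\nu_x(f)\,dx,\qquad Z_q^\mu=\tau_q[\one_{[-1/\mu,1/\mu]}].
\]
The functional $\tau_q$ is positive in $f$ and additive in $q$. Since $A_{\rho+c}=A_\rho-c$ for constants $c$,
\begin{equation}\label{shift}
    Z_q^\mu(\rho+c)=\tau_q[\one_{[c-1/\mu,\,c+1/\mu]}](\rho).
\end{equation}

\subsection{A scale of norms}
For $p\geq2$ and compact $K\subset V_+$, let
\[
    \|F\|_{p,\mu,K}=\inf\big\{\mu^{1/2}\|F_1\|_{L_2(K)}+\mu^{1/p}\|F_2\|_{L_p(K)}:F=F_1+F_2\text{ on }K\big\}.
\]
The powers of $\mu$ are what it will cost to take a supremum over $\lambda$. The $L_2$ part accommodates rare large values coming from low frequencies.

Put $\Phi(u)=\min\{u^2,u^p\}$. Then
\begin{equation}\label{orlicz}
    \|F\|_{p,\mu,K}\approx\inf\Big\{S>0:\mu\int_K\Phi(|F|/S)\,d\rho\leq1\Big\}.
\end{equation}
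For one inequality, split $F$ at height $S$. For the other, use $|F|\leq2\max\{|F_1|,|F_2|\}$ and $\Phi(u/C)\leq C^{-2}\Phi(u)$ for $C\geq1$. The norm is monotone in $|F|$. For $p'\leq p$ and $\mu'\leq\mu$ we have
\begin{equation}\label{norm_comparison}
    \|F\|_{p,\mu,K}\lesssim(\mu/\mu')^{1/2}\|F\|_{p',\mu',K},\qquad\|1\|_{p,\mu,K}\lesssim\mu^{1/p}.
\end{equation}

We write $\|F\|_{p,\mu}\lessapprox S$ to mean that for every compact $K\subset V_+$ and every $\eps>0$ we have $\|F\|_{p,\mu,K}\leq Ch^{-\eps}S$, uniformly in $h$, the frequencies and the cells involved. The quantity $S$ is always bounded below by a fixed power of $h$, so it absorbs errors of size $O(h^\infty)$.

\begin{lemma}\label{windows}
Let $\mu'\leq\mu$, and let $g$ be a Schwartz function.
\begin{enumerate}[{\rm (i)}]
\item If $\|Z_q^\mu\|_{p,\mu}\lessapprox S$, then $\|\tau_q[g(\mu\,\cdot)]\|_{p,\mu}\lessapprox S$.
\item If $\|Z_q^{\mu'}\|_{p,\mu'}\lessapprox S$, then $\|Z_q^\mu\|_{p,\mu}\lessapprox S$.
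\end{enumerate}
\end{lemma}
\begin{proof}
Let $K'\subset V_+$ be a compact neighbourhood of $K$. By \eqref{shift} and Lemma \ref{sobolev}(iii),
\[
    |\tau_q[g(\mu\,\cdot)](\rho)|\lesssim\sum_{|k|\leq\mu^{1/2}}(1+|k|)^{-2}Z_q^\mu(\rho+k/\mu)+O(h^\infty).
\]
For $\rho\in K$ and small $h$, the translates stay in $K'$. This proves (i).

For (ii), choose $\gtrsim\mu/\mu'$ numbers $c_k$ such that the intervals $[c_k-1/\mu,c_k+1/\mu]$ are disjoint and lie in $[-1/\mu',1/\mu']$. By \eqref{shift}, $\sum_kZ_q^\mu(\rho+c_k)\leq Z_q^{\mu'}(\rho)$. Since $\Phi(u)/u$ is increasing, $\Phi$ is superadditive. Therefore, for every $S'>0$,
\[
    \sum_k\Phi\big(Z_q^\mu(\rho+c_k)/S'\big)\leq\Phi\big(Z_q^{\mu'}(\rho)/S'\big).
\]
Integrating over $K'$ gives $\mu\int_K\Phi(Z_q^\mu/S')\lesssim\mu'\int_{K'}\Phi(Z_q^{\mu'}/S')$. Now use \eqref{orlicz}.
\end{proof}

\subsection{Square root cancellation}
The following is the main step of the proof.

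\begin{proposition}\label{decoupling}
Let $1\leq d\leq D$, $p=d(d+1)$, and
\[
    \max\{h\mu,\mu^{-1/d}\}\leq\delta'\leq\delta\leq1.
\]
Suppose that $\|Z_{q'}^\mu\|_{p,\mu}\lessapprox S$ for all cells $q'$ of side $\delta'$. Then for all cells $q$ of side $\delta$ and all $g\in\Gc$,
\[
    \|\tau_q[g(\mu\,\cdot)]\|_{p,\mu}\lessapprox(\delta/\delta')^{n/2}S.
\]
\end{proposition}
\begin{proof}
We may assume that $g$ has spectrum in $[-2,-\frac12]$. The other half is handled by complex conjugation. Fix $\eps>0$, a compact set $K$ and a compact neighbourhood $K'\subset V_+$ of $K$. Put $\sigma=h^{-\eps}\delta'$.

Let $\delta_0$ be a small constant. If $\sigma\geq\min\{\delta,\delta_0\}$, then $q$ contains $O(h^{-n\eps})$ cells of side $\delta'$. In this case Lemma \ref{windows}(i) and the triangle inequality give the bound with a loss of $h^{-(n+1)\eps}$. Otherwise, divide $q$ into cells $e$ of side $\sigma$. The same argument gives
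\begin{equation}\label{small_cell}
    \|\tau_e[g(\mu\,\cdot)]\|_{p,\mu,K'}\lesssim h^{-(n+1)\eps}S.
\end{equation}

Let $x_1,\ldots,x_n$ be the coordinates of the chart of $q$. Let $I_1\times\cdots\times I_n$ be the cube defining $e$, and $e^*$ the concentric cube of side $3\sigma$. Define $\pi_e:M\to M$ to be the identity on $e^*$, and to send every other point to a fixed point of $e$.

Choose $\chi\in C^\infty_c(V)$ supported in $K'$, with $0\leq\chi\leq1$ and $\chi=1$ on $K$. Let $\chi_h$ be obtained by smoothly truncating the Fourier transform of $\chi$ at radius $h^{-\eps/2}$. Then $|\chi-\chi_h|\lesssim h^N(1+|\rho|)^{-N}$ for all $N$. Define
\[
    F_e(\rho)=\chi_h(\rho)\,h^Q\Tr\big(\one_e\,g(\mu(h^mP-\rho\circ\pi_e))\big),\quad\rho\in V.
\]
Since $\sigma\geq h^{1-\eps}\mu$, Lemma \ref{locality} and the growth bound in Lemma \ref{support} show that
\begin{equation}\label{F_approx}
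    F_e=\chi\,\tau_e[g(\mu\,\cdot)]+O(h^N(1+|\rho|)^{-N})\quad\text{for all }N.
\end{equation}

By Lemma \ref{support}, every point $\xi$ of the spectrum of $F_e$ is within $O(h^{-\eps/2})$ of some $\mu t\xi'$. Here $\frac12\leq t\leq2$, and $\xi'$ is in the closed convex hull of $\{\ev_x:x\in e^*\}$. Let $a_i$ be the centre of $I_i$. Then $\langle\xi',1\rangle=1$ and $|\langle\xi',(x_i-a_i)^k\rangle|\leq(2\sigma)^k$. Also $\mu\sigma^k\geq h^{-\eps}$ for $0\leq k\leq d$. Consequently, for small $h$,
\begin{equation}\label{planks}
    \tfrac14\leq\mu^{-1}\langle\xi,1\rangle\leq4,\qquad\mu^{-1}|\langle\xi,(x_i-a_i)^k\rangle|\leq C\sigma^k,\quad1\leq k\leq d,\ 1\leq i\leq n.
\end{equation}

Choose $\psi\in C^\infty_c((\frac18,8)\times(-2C,2C)^d)$ equal to $1$ on $[\frac14,4]\times[-C,C]^d$. Let $\Pi_{i,I_i}$ be the Fourier multiplier on $V$ with symbol
\[
    \psi\Big(\big(\mu^{-1}\sigma^{-k}\langle\xi,(x_i-a_i)^k\rangle\big)_{k=0}^d\Big).
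\]
This is a convolution along the subspace spanned by $1,x_i,\ldots,x_i^d$, and the $L_1$ norm of its kernel depends only on $\psi$. Put $\Pi_e=\prod_i\Pi_{i,I_i}$. By \eqref{planks}, $\Pi_eF_e=F_e$.

Apply Theorem \ref{cone} on the cosets of this subspace, for $i=1,\ldots,n$ in turn. The multipliers commute, so Fubini's theorem and Minkowski's inequality give
\begin{equation}\label{linear_decoupling}
    \Big\|\sum_e\Pi_eu_e\Big\|_{L_s(V)}\lesssim h^{-\eps}\Big(\sum_e\|u_e\|_{L_s(V)}^2\Big)^{1/2},\quad s\in\{2,p\},
\end{equation}
for arbitrary $u_e\in L_s(V)$.

By \eqref{small_cell} and \eqref{F_approx}, we can write $F_e=u_e+v_e$ with
\[
    \mu^{1/2}\|u_e\|_{L_2(V)}+\mu^{1/p}\|v_e\|_{L_p(V)}\lesssim h^{-(n+1)\eps}S.
\]
On $K$ we have
\[
    \tau_q[g(\mu\,\cdot)]=\sum_e\Pi_eu_e+\sum_e\Pi_ev_e+O(h^\infty).
\]
There are at most $(\delta/\delta')^n$ cells $e$, so \eqref{linear_decoupling} yields $\|\tau_q[g(\mu\,\cdot)]\|_{p,\mu,K}\lesssim h^{-(n+2)\eps}(\delta/\delta')^{n/2}S$.
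\end{proof}

\section{Induction on scales}
Fix a Schwartz function $b$ with spectrum in $[-1,1]$ such that
\begin{equation}\label{majorant}
    b\geq\one_{[-1,1]}+|\theta-\theta*\varphi|.
\end{equation}
To construct it, take a Schwartz function $b_0\geq\one_{[-1,1]}$ with spectrum in $[-1,1]$. Put $b=\sum_{k}c_kb_0(\cdot-k)$, where $c_k$ is the supremum of the right side of \eqref{majorant} over $[k-1,k+1]$.

\begin{lemma}\label{density}
Let $0<\eps<\frac1{2r}$. There are functions $g_{\mu',\mu}$ in a bounded subset of $\Gc$ such that, for every Borel set $q$,
\[
    Z_q^\mu\leq\tau_q[b(\mu\,\cdot)]\leq C\,\mathrm{vol}(q)\frac{h^{-\eps}}{\mu}+\sum_{h^{-1/r+\eps}<\mu'\leq\mu}\frac{\mu'}{\mu}\big|\tau_q[g_{\mu',\mu}(\mu'\,\cdot)]\big|.
\]
The sum is over powers of $2$.
\end{lemma}
\begin{proof}
Put $\mu_*=h^{-\eps}$. If $\mu\leq\mu_*$, use Lemma \ref{sobolev}(iii). Otherwise,
\[
    b(\mu E)=\frac{\mu_*}\mu\beta(\mu_*E)+\sum_{\mu_*<\mu'\leq\mu}\frac{\mu'}\mu g_{\mu',\mu}(\mu'E),
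\]
where $\hat\beta(t)=\hat b(t\mu_*/\mu)\hat\varphi(t)$ and $\hat g_{\mu',\mu}(t)=\hat b(t\mu'/\mu)(\hat\varphi(t)-\hat\varphi(2t))$. These functions are bounded in the Schwartz space. Lemma \ref{sobolev}(iii) bounds the first term. By Proposition \ref{short_time}(i), the terms with $\mu'\leq h^{-1/r+\eps}$ contribute $O(h^\infty\mathrm{vol}(q))$.
\end{proof}

Put $\mu_{\max}=h^{-(D+1)/(D+2)}$, rounded down. For $\mu\leq\mu_{\max}$, let $d(\mu)$ be the least integer $d\geq1$ with $\mu\leq h^{-(d+1)/(d+2)}$, and put $p(\mu)=d(\mu)(d(\mu)+1)$.

\begin{proposition}\label{induction}
Let $n\geq4$ and $h^{-1/(2r)}\leq\mu\leq\mu_{\max}$. For all $g\in\Gc$ and all cells $q$ of side $\delta\geq h\mu$,
\begin{equation}\label{claim}
    \|\tau_q[g(\mu\,\cdot)]\|_{p(\mu),\mu}\lessapprox\delta^{n/2}h^\kappa.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: $\mu\leq h^{-1/2}$.} Here $p(\mu)=2$. Fix a small $\eps>0$. If $\mu\leq h^{-1/r+\eps}$, the left side of \eqref{claim} is $O(h^\infty)$ by Proposition \ref{short_time}(i).

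Suppose that $\mu>h^{-1/r+\eps}$. The function $Z^\mu_{q'}$ decreases with $\mu$. Applying Lemma \ref{density} at the largest frequency not exceeding $h^{-1/r+\eps}$, where the sum is empty, we find that every cell $q'$ of side $\delta'$ satisfies
\[
    \|Z_{q'}^\mu\|_{2,\mu,K}\lesssim\mu^{1/2}(\delta')^nh^{1/r-2\eps}.
\]
If $\delta\geq\mu^{-1}$, apply Proposition \ref{decoupling} with $d=1$ and $\delta'=\mu^{-1}\geq h\mu$. If $\delta<\mu^{-1}$, apply Lemma \ref{windows}(i) and use $\delta^n\leq\delta^{n/2}\mu^{-n/2}$. In both cases,
\[
    \|\tau_q[g(\mu\,\cdot)]\|_{2,\mu}\lessapprox\delta^{n/2}\mu^{-(n-1)/2}h^{1/r-2\eps}\leq\delta^{n/2}h^{\frac{n+1}{2r}-\frac{n+3}2\eps}.
\]
Since $\eps$ is arbitrary, \eqref{claim} holds in this range.

\emph{Step 2: $\mu>h^{-1/2}$.} Fix $0<\eta<\frac14$. We prove by induction on $l$ that \eqref{claim} holds with $h^{\kappa-\eta}$ in place of $h^\kappa$ whenever $\mu\leq\min\{h^{-1/2-l\eta},\mu_{\max}\}$. Only finitely many steps are needed, so the factors $h^{-\eps}$ implicit in $\lessapprox$ remain arbitrarily small. The case $l=0$ is Step 1.

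Let $\mu>h^{-1/2}$ be in the $(l+1)$st range. Put $d=d(\mu)$, $p=p(\mu)$, $t=h\mu$ and $\mu_1=h^\eta\mu$, rounded down. By the definition of $d$,
\begin{equation}\label{range}
    h^{-d/(d+1)}<\mu\leq h^{-(d+1)/(d+2)}.
\end{equation}
Let $q'$ be a cell of side $t$. The inductive hypothesis applies to $q'$ at every frequency $\mu'\in[h^{-1/(2r)},\mu_1]$, and $p(\mu')\leq p$. Lemma \ref{density} and \eqref{norm_comparison} therefore give
\[
    \|Z_{q'}^{\mu_1}\|_{p,\mu_1}\lessapprox t^n\mu_1^{-1+1/p}+\sum_{\mu'\leq\mu_1}\Big(\frac{\mu'}{\mu_1}\Big)^{1/2}t^{n/2}h^{\kappa-\eta}.
\]

To estimate the first term, note that
\[
    \Big(1+\frac1p\Big)\frac{d+1}{d+2}=\frac{d+1+1/d}{d+2}\leq1.
\]
Hence $h\mu^{1+1/p}\leq1$ by \eqref{range}. Since $n\geq4$ and $t\leq1$,
\[
    t^{n/2}\mu_1^{-1+1/p}\lesssim h^{-\eta}t^2\mu^{-1+1/p}=h^{1-\eta}\cdot h\mu^{1+1/p}\leq h^{\kappa-\eta}.
\]
Thus $\|Z_{q'}^{\mu_1}\|_{p,\mu_1}\lessapprox t^{n/2}h^{\kappa-\eta}$. By Lemma \ref{windows}(ii), the same bound holds for $\|Z_{q'}^\mu\|_{p,\mu}$.

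The first inequality in \eqref{range} says that $\mu^{-1/d}<t$. We may therefore apply Proposition \ref{decoupling} with $\delta'=t$, and obtain
\[
    \|\tau_q[g(\mu\,\cdot)]\|_{p,\mu}\lessapprox(\delta/t)^{n/2}\,t^{n/2}h^{\kappa-\eta}=\delta^{n/2}h^{\kappa-\eta}.
\]
This closes the induction. As $\eta$ is arbitrary, \eqref{claim} follows.
\end{proof}

\section{Proof of the remainder estimate}\label{final_section}
It remains to make the estimates uniform in $\lambda$. Changing $\lambda$ is the same as rescaling $\rho$, so we need a supremum along rays in $V$.

\begin{lemma}\label{rays}
Let $n\geq4$, $g\in\Gc$ and $h^{-1/(2r)}\leq\mu\leq\mu_{\max}$. Put $F=\tau_M[g(\mu\,\cdot)]$. For compact $K\subset V_+$ and $\eps>0$,
\[
    \Big\|\sup_{1\leq s\leq2^m}|F(s\rho)|\Big\|_{L_2(K)}\lesssim h^{\kappa-\eps}.
\]
\end{lemma}
\begin{proof}
Let $K'\subset V_+$ be a compact neighbourhood of $[1,2^m]\cdot K$, and let $p=p(\mu)$. By Proposition \ref{induction}, $F=F_1+F_2$ on $K'$, where
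\[
    \mu^{1/2}\|F_1\|_{L_2}+\mu^{1/p}\|F_2\|_{L_p}\lesssim h^{\kappa-\eps}.
\]
Extend $F_1$ and $F_2$ by zero.

By Lemma \ref{support} with $\pi=\mathrm{id}$, the function $F$ is defined on all of $V$, grows polynomially, and has spectrum in a ball of radius $O(\mu)$. So it is reproduced by convolution with a Schwartz kernel at scale $\mu^{-1}$. On $[1,2^m]\cdot K$ this gives $|F|\lesssim U_1+U_2+O(h^\infty)$, where
\[
    U_i=k_\mu*|F_i|,\qquad k_\mu(\rho)=\mu^{\dim V}(1+\mu|\rho|)^{-\dim V-1}.
\]
For $\rho\in K$ and $|s-s'|\leq\mu^{-1}$ we have $U_i(s\rho)\lesssim U_i(s'\rho)$. Therefore
\[
    \int_K\sup_sU_2(s\rho)^p\,d\rho\lesssim\mu\int_1^{2^m}\!\!\int_KU_2(s\rho)^p\,d\rho\,ds\lesssim\mu\|F_2\|_{L_p}^p.
\]
The same holds for $U_1$ with exponent $2$. Since $K$ has finite measure, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quantitative}]
It suffices to treat large $\Lambda$ which are powers of $2$. Let $h=\Lambda^{-1}$. For $\Lambda\leq\lambda\leq2\Lambda$, put $s=(h\lambda)^m\in[1,2^m]$. By \eqref{birman_schwinger} and the homogeneity of $\Wc$,
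\begin{equation}\label{rescale}
    h^Q\big(N(\lambda;\rho)-\Wc(\rho)\lambda^Q\big)=\tau_M[\theta](s\rho)-\Wc(s\rho).
\end{equation}

Fix a small $\eps>0$, and put $\mu_*=h^{-\eps}$. We have $\theta_\mu-\theta_{\mu/2}=g_0(\mu\,\cdot)$ for a fixed $g_0\in\Gc$. By \eqref{majorant},
\[
    |\tau_M[\theta]-\Wc|\leq|\tau_M[\theta_{\mu_*}]-\Wc|+\sum_{\mu_*<\mu\leq\mu_{\max}}|\tau_M[g_0(\mu\,\cdot)]|+\tau_M[b(\mu_{\max}\,\cdot)].
\]
Apply Proposition \ref{short_time}(ii) to the first term, Proposition \ref{short_time}(i) to the low frequencies in the sum, and Lemma \ref{density} to the last term. Uniformly on compact subsets of $V_+$, we get
\begin{equation}\label{final_decomposition}
    |\tau_M[\theta]-\Wc|\lesssim h^{1-(r+2)\eps}+\frac{h^{-\eps}}{\mu_{\max}}+\sum_{h^{-1/r+\eps}<\mu\leq\mu_{\max}}\Big(|\tau_M[g_0(\mu\,\cdot)]|+|\tau_M[g_{\mu,\mu_{\max}}(\mu\,\cdot)]|\Big).
\end{equation}
The sum has $O(\log(1/h))$ terms, and Lemma \ref{rays} applies to each of them. So the supremum over $s$ of the modulus of \eqref{rescale} has norm $O(h^{\kappa_D-(r+2)\eps})$ in $L_2(K)$.
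\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S_D$ be the set of $\rho\in C^\infty_+(M)$ for which \eqref{main_estimate} fails with $\kappa_D$ in place of $\kappa$. This is a Borel set, because $N(\lambda;\rho)$ is upper semicontinuous in $\rho$ and right-continuous in $\lambda$. It is invariant under multiplication by positive constants.

Let $\rho_0\in C^\infty(M,\Rl)$ and $V=V_D+\Rl\rho_0$. By Theorem \ref{quantitative}, for all compact $K\subset V_+$ and all $\eps>0$,
\[
    \int_K\sum_{k\geq0}2^{-2k(Q-\kappa_D+\eps)}\sup_{2^k\leq\lambda\leq2^{k+1}}|N(\lambda;\rho)-\Wc(\rho)\lambda^Q|^2\,d\rho<\infty.
\]
Hence $S_D\cap V$ is a null set in $V$. It follows that $S_D$ meets $\rho_0+V_D$ in a null set. This is immediate if $\rho_0\in V_D$. Otherwise, a subset of positive measure of $\rho_0+V_D$ would generate a cone of positive measure in $V$.

Thus normalised Lebesgue measure on a ball of $V_D$ shows that $S_D$ is shy. So is $\bigcup_DS_D$, and $\kappa_D\to\kappa$ as $D\to\infty$.
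\end{proof}

\begin{proof}[Proof of Corollary \ref{trace_corollary}]
Evaluating \eqref{main_estimate} at and just below $\lambda_j$ gives $\Wc(\rho)\lambda_j^Q=j+O(j^{1-\delta})$ for all $\delta<\kappa/Q$. Since $(1+\lambda_j^m)^{-Q/m}=\lambda_j^{-Q}(1+O(\lambda_j^{-1}))$, we get $\lambda(j,T)=\Wc(\rho)j^{-1}+O(j^{-1-\delta})$. Comparison with \eqref{ctt} shows that $\Wc(\rho)=\Res(T)/Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sr_corollary}]
Let $P$ be the sub-Laplacian of $(g,dx)$, which is Rockland of order $2$. The pairs $(g,dx)$ and $(\rho g,\rho\,dx)$ have the same Dirichlet form, so $\rho^{-1}P$ is the sub-Laplacian of the latter. Up to unitary equivalence, changing the volume form adds a bounded potential. This moves each $\lambda_j^2$ by $O(1)$, and so preserves \eqref{main_estimate}. Finally, $n\geq r+1$ for a bracket generating distribution, whence $\kappa>\frac12$.
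\end{proof}

\begin{remark}
If we replace $\mu_{\max}$ by $h^{-1/r+\eps}$, the sum in \eqref{final_decomposition} is empty. So Section \ref{euler_section} alone gives the remainder $O(\lambda^{Q-1/r+\eps})$ for every $\rho$ and in every dimension. Averaging over $\rho$ is what improves $1/r$ to $\kappa$.
\end{remark}

\appendix
\section{Decoupling for the cone over the moment curve}\label{appendix}
Let $d\geq1$. We identify $\xi=(\xi_0,\ldots,\xi_d)\in\Rl^{d+1}$ with a linear functional on polynomials of degree at most $d$, by $\langle\xi,x^k\rangle=\xi_k$. Fix $C\geq1$. For an interval $I$ with centre $a$, put
\[
    \Gamma_I(C)=\{\xi:\tfrac18\leq\xi_0\leq8,\ |\langle\xi,(x-a)^k\rangle|\leq C|I|^k\text{ for }1\leq k\leq d\}.
\]
Let $\mathcal U_I(C)\subset\Rl^d$ be the slice $\xi_0=1$ of this set. Up to constants, it is the box of dimensions $|I|\times\cdots\times|I|^d$ adapted to the curve $(x,\ldots,x^d)$ at $a$.

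The theorem of Bourgain, Demeter and Guth \cite{BDG} is the following; see \cite[Theorem 1.2 and Lemma 3.6]{GLYZ} for this formulation. Let $I$ range over the dyadic intervals of length $\sigma$ in $[0,1]$, and let $F_I\in L_p(\Rl^d)$ have spectrum in $\mathcal U_I(C)$, where $p=d(d+1)$. Then for every $\eps>0$,
\begin{equation}\label{BDG}
    \Big\|\sum_IF_I\Big\|_{L_p}\leq C_\eps\sigma^{-\eps}\Big(\sum_I\|F_I\|_{L_p}^2\Big)^{1/2}.
\end{equation}
We need the conical version, which follows by the method of \cite{PS,BD}.

\begin{theorem}\label{cone}
Let $p\in\{2,d(d+1)\}$, and let $I$ range over the dyadic intervals of length $\sigma\leq1$ in a fixed bounded interval. Then \eqref{BDG} holds for functions $F_I\in L_p(\Rl^{d+1})$ with spectrum in $\Gamma_I(C)$.
\end{theorem}
\begin{proof}
On $\Gamma_I(C)$ we have $\xi_1/\xi_0=a+O(\sigma)$. These sets therefore have bounded overlap, and the case $p=2$ follows from Plancherel's theorem.

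Let $p=d(d+1)$. An affine substitution in $x$ acts linearly on $\xi$, fixes $\xi_0$, and permutes the sets $\Gamma_I(C)$. So we may assume that the intervals lie in $[0,1]$. Fix an integer $L$, and let $\gamma$ be a power of $2$ with $2^{-L}\gamma^L\leq\sigma\leq\gamma^L$.

Split the range of $\xi_0$ into $O(\gamma^{-d})$ short intervals by a smooth partition of unity. The corresponding multipliers are uniformly bounded on $L_p$. At the cost of a factor $O(\gamma^{-d})$ and a scalar dilation, we may therefore assume that $1\leq\xi_0\leq1+\gamma^d$ on all of the spectra.

For a dyadic interval $J$ of length at least $\sigma$, put $F_J=\sum_{I\subseteq J}F_I$. By the binomial theorem, $F_J$ has spectrum in $\Gamma_J(C')$, where $C'$ depends only on $C$ and $d$.

Suppose that $|J|=\gamma^l$ with $0\leq l<L$, and make the substitution which takes $J$ to $[0,1]$. The dyadic subintervals $J'$ of length $\gamma^{l+1}$ become intervals of length $\gamma$. Replacing $\xi_0$ by $1$ changes $\langle\xi,(x-a)^k\rangle$ by at most $\gamma^d\leq\gamma^k$. So the projection of the spectrum of $F_{J'}$ to $(\xi_1,\ldots,\xi_d)$ lies in $\mathcal U_{J'}(C'+1)$. Apply \eqref{BDG} with the remaining variable frozen, and then use Minkowski's inequality. This gives
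\[
    \|F_J\|_{L_p}\lesssim_L\gamma^{-1/L}\Big(\sum_{J'\subset J}\|F_{J'}\|^2_{L_p}\Big)^{1/2}.
\]
Iterate this $L$ times, and pass from length $\gamma^L$ to length $\sigma$ by the triangle inequality. The total constant is $O_L(\gamma^{-d-1})=O_L(\sigma^{-(d+1)/L})$. Since $L$ is arbitrary, the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Anderson} R.~F.~V.~Anderson, \emph{The Weyl functional calculus}, J. Funct. Anal. 4 (1969), 240--267.
\bibitem{BD} J.~Bourgain and C.~Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.
\bibitem{BDG} J.~Bourgain, C.~Demeter and L.~Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016), 633--682.
\bibitem{CG} Y.~Canzani and J.~Galkowski, \emph{Logarithmic improvements in the Weyl law and exponential bounds on the number of closed geodesics are predominant}, arXiv:2204.11921.
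\bibitem{CP} W.~Choi and R.~Ponge, \emph{Privileged coordinates and nilpotent approximation of Carnot manifolds, I. General results}, J. Dyn. Control Syst. 25 (2019); arXiv:1709.09045.
\bibitem{CdV} Y.~Colin de Verdi\`ere, \emph{A proof of a Melrose's trace formula}, arXiv:2205.08744.
\bibitem{CHT} Y.~Colin de Verdi\`ere, L.~Hillairet and E.~Tr\'elat, \emph{Spectral asymptotics for sub-Riemannian Laplacians}, arXiv:2212.02920.
\bibitem{DH} S.~Dave and S.~Haller, \emph{The heat asymptotics on filtered manifolds}, J. Geom. Anal. 30 (2020), 337--389.
\bibitem{DH2} S.~Dave and S.~Haller, \emph{Graded hypoellipticity of BGG sequences}, Ann. Global Anal. Geom. 62 (2022), 721--789. Numbering as cited in \cite{DH}.
\bibitem{DS} M.~Dimassi and J.~Sj\"ostrand, \emph{Spectral asymptotics in the semi-classical limit}, Cambridge University Press, 1999.
\bibitem{vEY} E.~van Erp and R.~Yuncken, \emph{A groupoid approach to pseudodifferential calculi}, J. Reine Angew. Math. 756 (2019), 151--182.
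\bibitem{GLYZ} S.~Guo, Z.~K.~Li, P.-L.~Yung and P.~Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. 143 (2021); arXiv:1912.09798.
\bibitem{Hormander} L.~H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968), 193--218.
\bibitem{HSY} B.~Hunt, T.~Sauer and J.~Yorke, \emph{Prevalence: a translation-invariant ``almost every" on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992), 217--238.
\bibitem{LMSZ} S.~Liu, E.~McDonald, F.~Sukochev and D.~Zanin, \emph{Weyl asymptotic formulas in the nilpotent Lie group setting}, arXiv:2605.09306.
\bibitem{McDonald} E.~McDonald, \emph{Connes' trace theorem and the log-polyhomogeneous calculus for Carnot manifolds}, arXiv:2601.17794.
\bibitem{Metivier} G.~M\'etivier, \emph{Fonction spectrale et valeurs propres d'une classe d'op\'erateurs non elliptiques}, Comm. Partial Differential Equations 1 (1976), 467--519.
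\bibitem{Mourre} E.~Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981), 391--408.
\bibitem{PT} Y.~Petridis and J.~Toth, \emph{The remainder in Weyl's law for random two-dimensional flat tori}, Geom. Funct. Anal. 12 (2002), 756--775.
\bibitem{Ponge} R.~Ponge, \emph{Noncommutative geometry, spectral asymptotics, and semiclassical analysis, I. Main results}, arXiv:2604.15008.
\bibitem{PS} M.~Pramanik and A.~Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007), 61--103.
\bibitem{Savale} N.~Savale, \emph{Spectrum and abnormals in sub-Riemannian geometry: the 4D quasi-contact case}, arXiv:1909.00409.
\bibitem{Strichartz} R.~Strichartz, \emph{Spectral asymptotics on compact Heisenberg manifolds}, J. Geom. Anal. 26 (2016), 2450--2458.
\bibitem{Wegner} F.~Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B 44 (1981), 9--15.
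\end{thebibliography}

\end{document}
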